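\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathbf{I}}
\newcommand{\ma}{\mathbf{A}}
\newcommand{\mb}{\mathbf{B}}
\newcommand{\mc}{\mathbf{C}}
\newcommand{\me}{\mathbf{E}}
\newcommand{\mf}{\mathbf{F}}
\newcommand{\mg}{\mathbf{G}}
\newcommand{\mj}{\mathbf{J}}
\newcommand{\ml}{\mathbf{L}}
\newcommand{\mm}{\mathbf{M}}
\newcommand{\mn}{\mathbf{N}}
\newcommand{\mP}{\mathbf{P}}
\newcommand{\mq}{\mathbf{Q}}
\newcommand{\mr}{\mathbf{R}}
\newcommand{\ms}{\mathbf{S}}
\newcommand{\mt}{\mathbf{T}}
\newcommand{\mU}{\mathbf{U}}
\newcommand{\mv}{\mathbf{V}}
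\newcommand{\mw}{\mathbf{W}}
\newcommand{\mx}{\mathbf{X}}
\newcommand{\my}{\mathbf{Y}}
\newcommand{\mz}{\mathbf{Z}}
\newcommand{\mpi}{\boldsymbol{\Pi}}
\newcommand{\mgam}{\boldsymbol{\Gamma}}
\newcommand{\mxi}{\boldsymbol{\Xi}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\set}{\mathcal{K}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\Build}{\mathsf{Build}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Recovering Nonsymmetric Preconditioners:\\ Solving Markov Chains with Few Matrix-Vector Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that solving a black-box Markov chain does not require a number of matrix-vector products polynomial in its dimension, horizon, or mixing time. For an arbitrary stochastic matrix $\mP\in\R^{n\times n}$ and a discount factor $\gamma$ with horizon $H=\frac1{1-\gamma}$, we prove the following.
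\begin{itemize}
\item \textbf{With the transpose.} Value functions and PageRank vectors can be computed to accuracy $\eps$ from $\polylog(nH/\eps)$ products with $\mP$ and $\mP^\top$. Similar bounds hold for stationary distributions, nonsymmetric M-matrix systems, and Perron roots.
\item \textbf{Without the transpose.} Policy evaluation takes only $2^{O(\sqrt{\log(nH/\eps)})}$ calls to the Bellman operator, and PageRank takes the same number of products with $\mP^\top$ alone.
\end{itemize}
The best previous bound for general chains was $\widetilde O(\min\{n,H\})$, which is optimal among methods whose queries stay in the span of earlier answers. Our results come from two methods for learning a nonsymmetric preconditioner along a homotopy. The first recovers a spectral approximation of any Eulerian Laplacian from polylogarithmically many products.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

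Value iteration and power iteration are the basic algorithms for computing with Markov chains. They touch the transition matrix $\mP$ only through matrix-vector products, so they apply when $\mP$ is given implicitly, for example as a composition of operators. Their weakness is that the number of products grows linearly with the horizon or the mixing time. For reversible chains, Krylov methods reduce this dependence to a square root. For general chains they give no worst-case improvement. This leads to the following question.
\begin{equation}\label{eq:question}
\begin{gathered}
\textit{Given only matrix-vector access to a stochastic $\mP\in\R^{n\times n}$, does solving}\\
\textit{$(\id-\gamma\mP)v=r$ require polynomially many products in $\min\{n,\tfrac1{1-\gamma}\}$?}
\end{gathered}
\end{equation}
Two kinds of evidence suggest that it does. Goyal and Grand-Cl\'ement \cite{GG23} and Lee and Ryu \cite{LR23} prove that linear dependence on the horizon is necessary for methods obeying a \emph{span condition}, leaving open whether other methods can be faster. For general linear systems, the analogous Krylov lower bounds are known to hold against all randomized algorithms \cite{BHSW20,DEM26}.

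We answer \eqref{eq:question} in the negative. Our starting point is the matrix-dictionary recovery method of Jambulapati, Li, Musco, Shiragur, Sidford, and Tian \cite{JLM23}. It learns a preconditioner for a positive definite $\mb$ as a nonnegative combination of known positive semidefinite matrices, passing through $\mb+\lam\id$ for decreasing $\lam$. We carry this idea to nonsymmetric matrices, with the following consequences.
\begin{itemize}
\item \textbf{Markov chains and M-matrices.} With products on both sides, polylogarithmically many suffice (Theorems~\ref{thm:markovinf} and~\ref{thm:minf}).
\item \textbf{Transpose-free solvers.} With exactly the oracle used by value iteration or by power iteration, subpolynomially many suffice (Theorem~\ref{thm:oneinf}).
\item \textbf{Directed graph recovery.} An Eulerian Laplacian can be spectrally approximated from polylogarithmically many products (Theorem~\ref{thm:eulerinf}).
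\end{itemize}

\subsection{Markov chains and M-matrices}\label{ssec:intromarkov}

Let $\mP$ be row-stochastic, $\gamma\in(0,1)$, and $H:=\frac1{1-\gamma}$. \emph{Policy evaluation} asks for $(\id-\gamma\mP)^{-1}r$ to $\ell_\infty$ error $\eps$, where $\norm r_\infty\le1$. \emph{PageRank} asks for $(1-\gamma)(\id-\gamma\mP^\top)^{-1}p$ to $\ell_1$ error $\eps$, where $p$ is a distribution. We assume nothing about the sparsity, spectrum, or reversibility of $\mP$.

\begin{theorem}[Markov chains, informal, see Corollary~\ref{cor:markov}]\label{thm:markovinf}
Policy evaluation and PageRank can be solved with probability $\ge1-\delta$ using $\polylog(\frac{nH}{\eps\delta})$ products with $\mP$ and $\mP^\top$. The stationary distribution can be computed within the same bound, with the mixing time in place of $H$.
\end{theorem}

The property we exploit is the sign pattern of $\id-\gamma\mP$, so the result extends to other matrices with that pattern.

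\begin{theorem}[M-matrices, informal, see Theorem~\ref{thm:m} and Corollary~\ref{cor:perron}]\label{thm:minf}
Linear systems in an invertible, possibly nonsymmetric M-matrix of condition number $\kappa$ can be solved using $\polylog(\frac{n\kappa}{\eps\delta})$ products with it and its transpose. The same bound holds for approximating, within a factor $1+\eps$, the spectral radius of a nonnegative matrix whose Perron vector has entries within a factor $\kappa$ of each other.
\end{theorem}

\subsection{Solving without the transpose}\label{ssec:introone}

The Bellman operator $v\mapsto r+\gamma\mP v$ gives products with $\mP$ only, and power iteration uses products with $\mP^\top$ only. For general matrices this restriction is severe: without the transpose, even perfectly conditioned systems require $\Omega(n)$ products \cite{DEM26}. Markov chains escape this barrier.

\begin{theorem}[Transpose-free solver, informal, see Theorem~\ref{thm:one} and Corollary~\ref{cor:bellman}]\label{thm:oneinf}
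Policy evaluation can be solved with probability $\ge1-\delta$ using
\[2^{O(\sqrt{\log(nH/\eps)})}\cdot\polylog(1/\delta)\]
calls to the Bellman operator. For every constant $c>0$, the number of calls is also at most $H^c\polylog(\frac n{\eps\delta})$. The same bounds hold for PageRank, using products with $\mP^\top$ alone.
\end{theorem}

Thus the lower bounds of \cite{GG23,LR23} for policy evaluation fail, for the same oracle, once the span condition is dropped. The algorithm applies to any matrix whose resolvents are bounded in $\ell_\infty$. One consequence is an $n^{2+o(1)}$ time solver for polynomially conditioned inverses of nonsymmetric diagonally dominant matrices (Corollary~\ref{cor:dense}).

\subsection{Our framework: nonsymmetric recovery along a homotopy}\label{ssec:introframework}

The method of \cite{JLM23} has two layers. An inner loop runs matrix multiplicative weights (MMW), sketches each iterate with a few random vectors, and optimizes against the sketch over the dictionary. An outer homotopy supplies the rough preconditioner that the inner loop needs. We keep both layers and apply them to the cone of Eulerian Laplacians.

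\begin{theorem}[Eulerian recovery, informal, see Theorem~\ref{thm:euler}]\label{thm:eulerinf}
Let $\ml$ be an Eulerian Laplacian whose symmetric part $\mU$ has condition number $\kappa$ on $\one^\perp$. From $\poly(\frac1\eps\log\frac{n\kappa}\delta)$ products with $\ml$ and $\ml^\top$, we can compute an Eulerian Laplacian $\widehat\ml$ with $\norm{\mU^{\dagger/2}(\ml-\widehat\ml)\mU^{\dagger/2}}_2\le\eps$.
\end{theorem}

\paragraph{Sketching circulations.} The obstacle is the sketch. A symmetric Laplacian is a sum of positive semidefinite edge terms, so a sketch that preserves each edge term preserves every Laplacian at once. The skew part of an Eulerian Laplacian is a circulation. Its bilinear form measures signed area, which can exceed the energy by a factor $\Omega(n)$, as it does on a directed cycle. Edge-by-edge bounds are then too weak. Lemma~\ref{lem:area} shows that a small sketch nevertheless works simultaneously for all differences of spectrally close Eulerian Laplacians. The proof splits the sketching error into scales and rewrites each scale as a sum of areas swept by low-energy maps into the plane.

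\paragraph{Recovery on a distribution.} Without the transpose, Theorem~\ref{thm:eulerinf} is false (Proposition~\ref{prop:lower}). We instead learn preconditioners that are accurate only on the Gaussian distribution of the vectors they will be applied to. Sparse regression does this, because the rows of a resolvent have small $\ell_1$ norm. We compose these preconditioners in a recursion across scales. The result is a linear map that is highly accurate on a standard Gaussian input, and hence on every input. It then labels the training data for the next scale of the homotopy.

\paragraph{Further work.} Theorems~\ref{thm:markovinf}, \ref{thm:minf} and~\ref{thm:eulerinf} bound the number of products; their remaining computation is polynomial but not nearly linear. We have not optimized logarithmic factors, and we do not know whether the bound in Theorem~\ref{thm:oneinf} can be made polylogarithmic. Our results do not cover the nonlinear Bellman optimality operator.

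\subsection{Comparison to prior work}\label{ssec:prior}

\paragraph{Query bounds.} To our knowledge, the best earlier bound for \eqref{eq:question} on general chains, with or without the transpose, was the smaller of $n$ (read the matrix) and $\widetilde O(H)$ (iterate). The accelerated rates of \cite{GG23,AGQS22} require reversibility or restrictions on the spectrum. Work on learning structured matrices from products \cite{AAC25,MR26} measures Frobenius error, and its bounds are polynomial in $n$ for dense chains. Limits on learning an operator without its adjoint are studied in \cite{BHOT24}.

\paragraph{Symmetric recovery.} The closest results are those of \cite{JLM23}, which imply polylogarithmic query bounds for undirected Laplacians and symmetric M-matrices. Jambulapati, Li, and Tian \cite{JLT25} sparsify an implicit undirected Laplacian with almost-linear additional time. Neither work handles a skew part.

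\paragraph{Directed Laplacian solvers.} Explicitly given chains can be solved in nearly-linear time \cite{CKP16,CKP17,CKK18,AJSS19}. These solvers read and subsample individual edges, which is not possible in our model. We take from them the notion of Eulerian spectral approximation \cite{CKP17} and the reduction from M-matrices to Eulerian systems by gradual rescaling \cite{CKP16,AJSS19}. Section~\ref{sec:m} reproves that reduction in order to count its products.

\paragraph{Other ingredients.} Lemma~\ref{lem:area} combines multiscale filling, in the spirit of \cite{FF60}, with a spiral substitution reminiscent of \cite{Nas54}. A Euclidean relative is the characterization of form-bounded drifts in \cite{MV06}. Fitting a multilevel solver to test vectors is the idea behind bootstrap algebraic multigrid \cite{BBKL11}. Our regression step is the square-root Lasso \cite{BCW11}, analyzed using \cite{RWY10}.

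\subsection{Organization}

Section~\ref{sec:prelims} fixes notation. Section~\ref{sec:euler} proves Theorem~\ref{thm:eulerinf}, and Section~\ref{sec:m} derives Theorems~\ref{thm:markovinf} and~\ref{thm:minf} from it. Section~\ref{sec:one} proves Theorem~\ref{thm:oneinf} and is independent of Sections~\ref{sec:euler} and~\ref{sec:m}. Two short proofs appear in Appendix~\ref{app:deferred}.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Model.} Throughout, $n\ge2$ and $\eps,\delta\in(0,\frac12]$. Matrices have arbitrary real entries, queries are adaptive, and products are exact, as in the lower bounds of \cite{BHSW20,DEM26}. Running times count real arithmetic operations. We allow Gaussian sampling and, in Sections~\ref{sec:euler} and~\ref{sec:m}, symmetric eigendecomposition. Bounds on condition numbers and mixing times are given to the algorithm.

\paragraph{Matrices.} We write $\norm\cdot_p$ for the $\ell_p$ norm and its operator norm, $\ip\ma\mb:=\sum_{ij}\ma_{ij}\mb_{ij}$, $\sym\ma:=\frac12(\ma+\ma^\top)$, and $|\ma|$ for the entrywise absolute value. The projection onto $\one^\perp$ is $\mpi$.

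A \emph{Z-matrix} has nonpositive off-diagonal entries. An \emph{Eulerian Laplacian} is a Z-matrix with zero row and column sums, and a \emph{Laplacian} is a symmetric one. A Laplacian $\mw$ is \emph{connected} if it is positive definite on $\one^\perp$. In that case $\lam_{\min}(\mw)$, $\lam_{\max}(\mw)$ and their ratio $\kappa(\mw)\ge1$ refer to that subspace. For $\mb$ with zero row and column sums, define
\[\norm\mb_\mw:=\norm{\mw^{\dagger/2}\mb\mw^{\dagger/2}}_2.\]
This is the least $c$ such that $|x^\top\mb y|\le c\sqrt{x^\top\mw x}\sqrt{y^\top\mw y}$ for all $x,y$. Consequently,
\begin{equation}\label{eq:compare}
\mv\preceq c\mw\implies\norm\mb_\mw\le c\norm\mb_\mv,\qquad\text{and}\qquad\pm\sym\mb\preceq\norm\mb_\mw\mw.
\end{equation}
For a Laplacian $\mw$ and a metric $d$ on $[n]$, let $\en_\mw(d):=\sum_{i<j}|\mw_{ij}|d_{ij}^2$.

\paragraph{Standard tools.} We use the MMW regret bound, proved for completeness in Appendix~\ref{app:deferred}, and Gaussian concentration.

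\begin{fact}[see \cite{AK07}]\label{fact:mmw}
Let $\mg_0,\dots,\mg_{T-1}$ be symmetric $2n\times2n$ matrices with $\norm{\mg_t}_2\le2$, and let $0<\eta\le\frac12$. Set $\ms_t:=\eta\sum_{s<t}\mg_s$ and $\my_t:=e^{\ms_t}/\Tr e^{\ms_t}$. Then
\[\lam_{\max}\Big(\frac1T\sum_t\mg_t\Big)\le\frac1T\sum_t\ip{\my_t}{\mg_t}+4\eta+\frac{\ln(2n)}{\eta T}.\]
\end{fact}

\begin{fact}\label{fact:gauss}
Let $\xi,\xi'$ be centered and jointly Gaussian with variances at most $1$, and let $\theta\in(0,1)$. The mean of $k$ independent copies of $\xi\xi'$ is within $\theta$ of $\E\xi\xi'$ with probability $\ge1-4e^{-k\theta^2/8}$.
\end{fact}

Fact~\ref{fact:gauss} follows from the $\chi^2$ tail bound and the identity $4\xi\xi'=(\xi+\xi')^2-(\xi-\xi')^2$.

\section{Recovering Eulerian Laplacians}\label{sec:euler}

We first prove the sketching bound in Section~\ref{ssec:sketch}. Section~\ref{ssec:warm} uses it to refine a rough approximation, and Section~\ref{ssec:homotopy} removes the need for a rough approximation.

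\subsection{Sketching circulations}\label{ssec:sketch}

The following inequality is deterministic. In its application, $\ma$ is the skew part of the sketching error and $\mf$ is the difference of two circulations.

\begin{lemma}\label{lem:area}
Let $d$ be a metric on $[n]$ whose nonzero distances lie within a factor $\Phi$ of each other. Let $\ma$ be skew-symmetric with
\begin{equation}\label{eq:areahyp}
|(e_a-e_b)^\top\ma(e_{a'}-e_{b'})|\le d_{ab}\,d_{a'b'}\quad\text{for all }a,b,a',b'\in[n].
\end{equation}
Then for every skew-symmetric $\mf$ with $\mf\one=0$ and every connected Laplacian $\mw$,
\[|\ip\mf\ma|\le O\big(\log^2n\,\log(2\Phi)\big)\cdot\Big(\norm\mf_\mw\,\en_\mw(d)+\sum_{i,j}|\mf_{ij}|d_{ij}^2\Big).\]
\end{lemma}

\begin{proof}
\emph{Splitting into scales.} Let $\sigma_1$ be the smallest nonzero distance and $\sigma_m:=2^{m-1}\sigma_1$. Let $M=O(\log2\Phi)$ be the first index for which $\sigma_M$ is at least the diameter. Define row-stochastic matrices $\mq_0:=\id$, $\mq_{M+1}:=\frac1n\one\one^\top$, and
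\[[\mq_m]_{ia}:=\frac{e^{-d_{ia}/\sigma_m}}{\sum_be^{-d_{ib}/\sigma_m}}\qquad(1\le m\le M).\]
Put $\ma_m:=\mq_m\ma\mq_m^\top$. Then $\ma_0=\ma$, and $\ma_{M+1}=0$ by skew-symmetry. It therefore suffices to bound each $|\ip\mf{\ma_m-\ma_{m+1}}|$ by $O(\log^2n)$ times the parenthesized quantity.

Fix $0\le m\le M$ and let $\sigma:=\sigma_{\max\{m,1\}}$. For $\mq\in\{\mq_m,\mq_{m+1}\}$ and all $i$,
\begin{equation}\label{eq:moment}
\sum_a\mq_{ia}d_{ia}^2=O(\sigma^2\log^2n).
\end{equation}
This is immediate for $\mq_0$ and $\mq_{M+1}$. Any other $\mq$ has a scale $\sigma'\le2\sigma$ and satisfies $\mq_{ia}\le e^{-d_{ia}/\sigma'}$, since its denominator is at least $1$. The terms with $d_{ia}\le2\sigma'\ln n$ total at most $(2\sigma'\ln n)^2$. Each remaining term is at most $\frac1nd_{ia}^2e^{-d_{ia}/(2\sigma')}=O(\sigma^2/n)$.

Let $\mu_i$ be the distribution on pairs $u=(a,a')$ given by $\mu_i(u):=[\mq_m]_{ia}[\mq_{m+1}]_{ia'}$. For $u=(a,a')$ and $v=(b,b')$, define
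\[q(u,v):=\ma_{ab}+\ma_{bb'}+\ma_{b'a'}+\ma_{a'a}=(e_{b'}-e_a)^\top\ma(e_{a'}-e_b).\]
Note that $q(v,u)=-q(u,v)$. With $h_i:=\sum_{a,a'}\mu_i(a,a')\ma_{aa'}$, we have
\[\sum_{u,v}\mu_i(u)\mu_j(v)q(u,v)=[\ma_m-\ma_{m+1}]_{ij}+h_j-h_i.\]
Since $\mf$ has zero row and column sums, the $h$ terms cancel when paired with $\mf$:
\begin{equation}\label{eq:onescale}
\ip\mf{\ma_m-\ma_{m+1}}=\sum_{i,j}\mf_{ij}\sum_{u,v}\mu_i(u)\mu_j(v)q(u,v).
\end{equation}
By \eqref{eq:areahyp}, $|q(u,v)|\le\frac12(d_{ab'}^2+d_{a'b}^2)$. The triangle inequality and \eqref{eq:moment} give, for all $i,j$ including $i=j$,
\begin{equation}\label{eq:qmoment}
\sum_{u,v}\mu_i(u)\mu_j(v)|q(u,v)|=O(d_{ij}^2+\sigma^2\log^2n).
\end{equation}
If $m=0$, then $\sigma\le d_{ij}$ whenever $\mf_{ij}\ne0$, so \eqref{eq:onescale} and \eqref{eq:qmoment} already give the bound. Assume from now on that $m\ge1$.

\emph{Polar coordinates.} All $\mu_i(u)$ are now positive, and the triangle inequality gives $|\ln\mu_i(u)-\ln\mu_j(u)|\le3d_{ij}/\sigma$. For each pair $(u,v)$, which we suppress in the notation, set
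\[r_i:=\sqrt{\mu_i(u)\mu_i(v)},\qquad\phi_i:=\tfrac12\ln\frac{\mu_i(v)}{\mu_i(u)}.\]
Then
\begin{equation}\label{eq:lip}
|\phi_i-\phi_j|\le3d_{ij}/\sigma,\qquad|\ln r_i-\ln r_j|\le3d_{ij}/\sigma.
\end{equation}
Moreover $\mu_i(u)\mu_j(v)=r_ir_je^{\phi_j-\phi_i}$ and $\mu_i(v)\mu_j(u)=r_ir_je^{\phi_i-\phi_j}$. By antisymmetry of $q$, the right side of \eqref{eq:onescale} equals
\begin{equation}\label{eq:sinh}
\sum_{u,v}q(u,v)\sum_{i,j}\mf_{ij}\,r_ir_j\sinh(\phi_j-\phi_i).
\end{equation}

\emph{Replacing $\sinh$ by $\sin$.} Let $c_{ij}:=\min\{1,d_{ij}^2/\sigma^2\}$. For all real $t$, we have $|\sinh t-\sin t|\le2\min\{1,t^2\}\cosh t$. Since $|q|$ is symmetric, $\sum_{u,v}|q(u,v)|r_ir_j\cosh(\phi_j-\phi_i)$ equals the left side of \eqref{eq:qmoment}. By \eqref{eq:lip}, replacing $\sinh$ by $\sin$ therefore changes \eqref{eq:sinh} by at most
\[\sum_{i,j}|\mf_{ij}|\cdot O\big(c_{ij}(d_{ij}^2+\sigma^2\log^2n)\big)=O(\log^2n)\sum_{i,j}|\mf_{ij}|d_{ij}^2.\]

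\emph{Using the spectral bound.} Let $x_i:=r_i\cos\phi_i$ and $y_i:=r_i\sin\phi_i$, so that $r_ir_j\sin(\phi_j-\phi_i)=x_iy_j-y_ix_j$. After the replacement, the inner sum in \eqref{eq:sinh} is $2x^\top\mf y$, and
\[|2x^\top\mf y|\le\norm\mf_\mw(x^\top\mw x+y^\top\mw y).\]
By \eqref{eq:lip},
\[(x_i-x_j)^2+(y_i-y_j)^2=(r_i-r_j)^2+2r_ir_j\big(1-\cos(\phi_i-\phi_j)\big)=O(c_{ij})(r_i^2+r_j^2).\]
Finally, \eqref{eq:qmoment} with $i=j$ says that $\sum_{u,v}|q(u,v)|r_i^2=O(\sigma^2\log^2n)$. So the modified sum has absolute value at most
\[\norm\mf_\mw\sum_{i<j}|\mw_{ij}|\cdot O(c_{ij}\sigma^2\log^2n)=O(\log^2n)\,\norm\mf_\mw\,\en_\mw(d).\qedhere\]
\end{proof}

We deduce that one small sample is accurate for all nearby pairs of Eulerian Laplacians. This uniformity is needed because the algorithm chooses a Laplacian after seeing the sample.

\begin{lemma}\label{lem:uniform}
Let $\mw$ be a connected Laplacian, let $(x,y)$ be a centered Gaussian vector in $\R^n\times\R^n$, and let $\tau:=\E[x^\top\mw x+y^\top\mw y]$. Draw independent copies $\{(x_s,y_s)\}_{s\in[k]}$, where $k\ge C\eps^{-2}\log^7(n\kappa(\mw)/\delta)$ for a large constant $C$. With probability $\ge1-\delta$,
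\[\Big|\frac1k\sum_sx_s^\top(\mb-\mb')y_s-\E\,x^\top(\mb-\mb')y\Big|\le\eps\tau\]
holds simultaneously for all Eulerian Laplacians $\mb,\mb'$ with $\sym\mb\preceq2\mw$, $\sym\mb'\preceq2\mw$ and $\norm{\mb-\mb'}_\mw\le2$.
\end{lemma}

\begin{proof}
If $\tau=0$, then $x$ and $y$ are multiples of $\one$ and the claim is trivial. Otherwise let $\zeta:=\sqrt{\tau/\Tr\mw}$. Define a metric by $d_{ii}:=0$ and
\[d_{ij}:=\zeta+\big(\E\ip{e_i-e_j}x^2+\E\ip{e_i-e_j}y^2\big)^{1/2}\qquad(i\ne j).\]
The expression under the root is at most $2\tau/\lam_{\min}(\mw)\le2n\kappa(\mw)\zeta^2$. So the nonzero distances lie within a factor $\Phi=1+\sqrt{2n\kappa(\mw)}$. For any Laplacian $\mv\preceq2\mw$,
\begin{equation}\label{eq:energy}
\en_\mv(d)\le\zeta^2\Tr\mv+2\E[x^\top\mv x+y^\top\mv y]\le6\tau.
\end{equation}
Let $\mgam:=\frac1k\sum_sx_sy_s^\top-\E xy^\top$. By Fact~\ref{fact:gauss} and a union bound, with probability $\ge1-\delta$,
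\[|(e_a-e_b)^\top\mgam(e_{a'}-e_{b'})|\le\theta\,d_{ab}d_{a'b'}\text{ for all }a,b,a',b',\quad\text{where }\theta=O\Big(\sqrt{\tfrac{\log(n/\delta)}k}\Big).\]
Condition on this event. We must bound $\ip{\mb-\mb'}\mgam$. Expanding $\sym\mb$ and $\sym\mb'$ into edge terms and using \eqref{eq:energy} gives $|\ip{\sym(\mb-\mb')}\mgam|\le12\theta\tau$.

Let $\mf$ be the skew part of $\mb-\mb'$. Then $\mf\one=0$ and $\norm\mf_\mw\le2$. Because $\mb$ and $\mb'$ are Z-matrices, $|\mf_{ij}|\le|[\sym\mb]_{ij}|+|[\sym\mb']_{ij}|$, so $\sum_{i,j}|\mf_{ij}|d_{ij}^2\le24\tau$. Lemma~\ref{lem:area} with $\ma=\frac1{2\theta}(\mgam-\mgam^\top)$ gives
\[|\ip\mf\mgam|=O(\theta\tau\log^2n\,\log2\Phi).\]
By the choice of $k$, the two contributions total at most $\eps\tau$.
\end{proof}

\subsection{Recovery with a warm start}\label{ssec:warm}

Suppose we have product access to an Eulerian Laplacian $\ml$ and its transpose. Suppose we also know a connected Laplacian $\mw$ and an Eulerian Laplacian $\ml_0$ with
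\begin{equation}\label{eq:warm}
\sym\ml_0\preceq\mw,\qquad\norm{\ml-\ml_0}_\mw\le1.
\end{equation}
Let $\set$ be the convex set of Eulerian Laplacians $\mb$ with $\norm{\mb-\ml_0}_\mw\le1$. It contains $\ml$. By \eqref{eq:compare}, every $\mb\in\set$ satisfies $\sym\mb\preceq2\mw$ and $\norm{\ml-\mb}_\mw\le2$. Linear optimization over $\set$ takes the place of the packing oracle of \cite{JLM23}. Define
\[\mg(\mb):=\begin{pmatrix}0&\me\\\me^\top&0\end{pmatrix},\qquad\me:=\mw^{\dagger/2}(\ml-\mb)\mw^{\dagger/2}.\]
This is affine in $\mb$, and $\lam_{\max}(\mg(\mb))=\norm{\mg(\mb)}_2=\norm{\ml-\mb}_\mw$.

\paragraph{Algorithm $\mathsf{Refine}(\ml_0,\mw,\eps,\delta)$.} Let $\eta:=\eps/16$ and $T:=\lceil64\eps^{-2}\ln(2n)\rceil$. Let $k$ be the sample size of Lemma~\ref{lem:uniform} for accuracy $\eps/32$ and failure probability $\delta/T$. Let $f$ be a Taylor polynomial of $e^{z/2}$ with $|f(z)^2e^{-z}-1|\le\eps/16$ for $|z|\le2\eta T$; degree $O(\eps^{-1}\log n)$ suffices. For $t=0,\dots,T-1$:
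\begin{enumerate}
\item Let $\ms_t:=\eta\sum_{t'<t}\mg(\mb_{t'})$, represented implicitly.
\item For $s\in[k]$, draw a fresh standard Gaussian $g_s\in\R^{2n}$ and compute $f(\ms_t)g_s$. Multiply its two halves by $\mw^{\dagger/2}$ to obtain $x_s$ and $y_s$.
\item Find $\mb_t\in\set$ maximizing $\frac1k\sum_sx_s^\top\mb y_s$ over $\mb\in\set$, to additive error $\eps/16$.
\end{enumerate}
Return $\widehat\ml:=\frac1T\sum_t\mb_t$.

\begin{lemma}\label{lem:refine}
Under \eqref{eq:warm}, with probability $\ge1-\delta$, $\mathsf{Refine}$ returns an Eulerian Laplacian with $\norm{\ml-\widehat\ml}_\mw\le\eps$. It uses $O(\eps^{-5}\log^9\frac{n\kappa(\mw)}{\eps\delta})$ products and polynomial time.
\end{lemma}

\begin{proof}
Fix $t$ and condition on the earlier iterations. Let $N_t:=\Tr e^{\ms_t}$, which is at least $1$ because $\Tr\ms_t=0$. Since $\norm{\ms_t}_2\le2\eta T$, the matrices $f(\ms_t)^2$ and $e^{\ms_t}$ differ by at most $\eps N_t/16$ in trace norm.

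The pairs in Step 2 are independent copies of a centered Gaussian pair $(x,y)$ with $\tau\le\Tr f(\ms_t)^2\le2N_t$. Since $\ml\in\set$, Step 3 ensures $\frac1k\sum_sx_s^\top(\ml-\mb_t)y_s\le\eps/16$. On the event of Lemma~\ref{lem:uniform},
\[\ip{f(\ms_t)^2}{\mg(\mb_t)}=2\,\E_{x,y}\,x^\top(\ml-\mb_t)y\le2\Big(\frac\eps{16}+\frac\eps{32}\cdot2N_t\Big)\le\frac{\eps N_t}4.\]
Hence $\ip{e^{\ms_t}/N_t}{\mg(\mb_t)}\le\frac\eps4+\frac\eps8$. With probability $\ge1-\delta$ this holds for every $t$, and then Fact~\ref{fact:mmw} gives
\[\norm{\ml-\widehat\ml}_\mw\le\tfrac{3\eps}8+\tfrac\eps4+\tfrac\eps4\le\eps.\]

Multiplying by $\ms_t$ costs one product with $\ml$ and one with $\ml^\top$, since the $\mb_{t'}$ are explicit. The total is $2Tk\deg f$ products, as claimed.

Step 3 uses no products. Among matrices with zero row and column sums, $\set$ contains the Frobenius ball of radius $\frac{\lam_{\min}(\mw)}{2n}$ around $\ml_0+\frac12\lam_{\min}(\mw)\mpi$, and lies within distance $\sqrt n\lam_{\max}(\mw)$ of $\ml_0$. So the ellipsoid method \cite{GLS88} implements Step 3 in polynomial time.
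\end{proof}

\subsection{Homotopy method}\label{ssec:homotopy}

\begin{theorem}\label{thm:euler}
Let $\ml$ be an Eulerian Laplacian such that $\mU:=\sym\ml$ satisfies $\mpi\preceq\mU\preceq\kappa\mpi$. Using $O(\eps^{-5}\log^{10}\frac{n\kappa}{\eps\delta})$ products with $\ml$ and $\ml^\top$ and polynomial time, we can compute an Eulerian Laplacian $\widehat\ml$ such that $\norm{\ml-\widehat\ml}_\mU\le\eps$ with probability $\ge1-\delta$.
\end{theorem}

\begin{proof}
Let $\lam_j:=16\kappa\cdot2^{-j}$ and $\mv_j:=\mU+\lam_j\mpi$ for $0\le j\le J:=\lceil\log_2(16\kappa)\rceil$. We maintain an explicit Eulerian Laplacian $\ml_j$ with $\norm{\ml-\ml_j}_{\mv_j}\le\frac18$. The diagonal entries of $\ml$ are at most $\kappa$, so $\norm\ml_2\le\sqrt{\norm\ml_1\norm\ml_\infty}\le2\kappa$. We may therefore start from $\ml_0=0$.

Given $\ml_j$, let $\mw:=\sym\ml_j+\lam_{j+1}\mpi$. Since $\mv_j\preceq2\mv_{j+1}$, \eqref{eq:compare} gives in turn
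\[\norm{\ml-\ml_j}_{\mv_{j+1}}\le\tfrac14,\qquad\tfrac34\mv_{j+1}\preceq\mw\preceq\tfrac54\mv_{j+1},\qquad\norm{\ml-\ml_j}_\mw\le\tfrac13.\]
Thus \eqref{eq:warm} holds for $\ml_j$ and $\mw$, and $\kappa(\mw)=O(\kappa)$. Let $\ml_{j+1}:=\mathsf{Refine}(\ml_j,\mw,\frac\eps{10},\frac\delta J)$. By Lemma~\ref{lem:refine} and \eqref{eq:compare}, $\norm{\ml-\ml_{j+1}}_{\mv_{j+1}}\le\frac\eps8$, which restores the invariant. Finally $\mv_J\preceq2\mU$, so $\widehat\ml:=\ml_J$ has the required accuracy.
\end{proof}

\section{M-matrices and Markov chains}\label{sec:m}

An \emph{invertible M-matrix} is an invertible Z-matrix $\mm$ with $\mm^{-1}\ge0$ entrywise. For $\lam\ge0$, the shift $\mm_\lam:=\mm+\lam\id$ is again an invertible M-matrix, and $0\le\mm_\lam^{-1}\le\mm^{-1}$ entrywise \cite[Chapter 6]{BP94}. We normalize so that $\norm\mm_2\le1$ and $\norm{\mm^{-1}}_2\le\kappa$. Then $\norm{\mm_\lam^{-1}}_2\le\kappa$ as well.

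Call an explicit matrix $\mz$ a \emph{preconditioner} for $\mm_\lam$ if
\[\norm{(\id-\mz\mm_\lam)^m}_2\le(n\kappa)^{O(1)}2^{-m}\quad\text{for all }m\ge0.\]
In that case $\mz^{(m)}:=\sum_{i<m}(\id-\mz\mm_\lam)^i\mz$ satisfies $\mm_\lam^{-1}-\mz^{(m)}=(\id-\mz\mm_\lam)^m\mm_\lam^{-1}$. So $\mz^{(m)}$ is within $\eps$ of $\mm_\lam^{-1}$ for $m=O(\log\frac{n\kappa}\eps)$. It and its transpose can each be applied with at most $m$ products.

\subsection{M-matrix solver}

Following \cite{CKP16,AJSS19}, we alternate between finding a diagonal scaling and building a preconditioner.

\begin{lemma}\label{lem:scaled}
Let $0\le\lam\le2$. Given $x,y\in\R^n$ such that all entries of $\mm_\lam x$ and $\mm_\lam^\top y$ lie in $[\frac12,\frac32]$, we can compute a preconditioner for $\mm_\lam$ with probability $\ge1-\delta$ using $O(\log^{10}\frac{n\kappa}\delta)$ products.
\end{lemma}

\begin{proof}
Since $\mm_\lam^{-1}\ge0$, the vectors $x,y$ are nonnegative. As $\mm_\lam$ is a Z-matrix with diagonal at most $3$, their entries lie in $[\frac16,\frac32\sqrt n\kappa]$. Let $\mx,\my$ be the corresponding diagonal matrices, and let $\mc:=\my\mm_\lam\mx$. This is a Z-matrix with all row and column sums at least $\frac1{12}$. Hence $\mv:=\sym\mc$ satisfies $\frac1{12}\id\preceq\mv\preceq7n\kappa^2\id$.

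Let $\mj:=(\id,\,-\one)\in\R^{n\times(n+1)}$. Then $12\mj^\top\mc\mj$ is an Eulerian Laplacian on $n+1$ vertices. The nonzero eigenvalues of $\mj^\top\mj$ lie in $[1,n+1]$, so Theorem~\ref{thm:euler} applies with condition number $(n\kappa)^{O(1)}$. Run it with $\eps=\frac13$. The output has zero row and column sums, so it equals $12\mj^\top\widehat\mc\mj$, where $12\widehat\mc$ is its leading $n\times n$ block. Since $\mj$ is surjective,
\[\norm{\mv^{-1/2}(\widehat\mc-\mc)\mv^{-1/2}}_2\le\tfrac13.\]
It follows that $\sym(\mv^{-1/2}\widehat\mc\mv^{-1/2})\succeq\frac23\id$, so $\norm{\mv^{1/2}\widehat\mc^{-1}\mv^{1/2}}_2\le\frac32$. Multiplying the two bounds gives $\norm{\mv^{1/2}(\id-\widehat\mc^{-1}\mc)\mv^{-1/2}}_2\le\frac12$.

Return $\mz:=\mx\widehat\mc^{-1}\my$. Then $\id-\mz\mm_\lam=\mx(\id-\widehat\mc^{-1}\mc)\mx^{-1}$. Both $\mx$ and $\mv$ have condition number $(n\kappa)^{O(1)}$, so $\mz$ is a preconditioner.
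\end{proof}

\begin{theorem}\label{thm:m}
Let $\mm$ be an invertible M-matrix with $\norm\mm_2\le1$ and $\norm{\mm^{-1}}_2\le\kappa$. Using $O(\log^{11}\frac{n\kappa}\delta)$ products with $\mm$ and $\mm^\top$ and polynomial time, we can compute a preconditioner for $\mm$ with probability $\ge1-\delta$. Afterwards, for any $b$, we can compute $\mm^{-1}b$ or $\mm^{-\top}b$ to $\ell_2$ error $\eps\norm b_2$ using $O(\log\frac{n\kappa}\eps)$ products.
\end{theorem}

\begin{proof}
The matrix $\frac12\id$ is a preconditioner for $\mm_2$. From a preconditioner $\mz$ for $\mm_\lam$ we obtain one for $\mm_{\lam'}$, where $\lam':=\lam/2$ if $\lam>\frac1{2n\kappa^2}$ and $\lam':=0$ otherwise. This reaches $\mm$ after $O(\log n\kappa)$ phases.

For the analysis, let $z:=\mm^{-1}\one$, whose entries lie in $[1,\sqrt n\kappa]$, and let $\norm v_z:=\max_i|v_i|/z_i$. The induced operator norm is within a factor $n\kappa$ of $\norm\cdot_2$. From $\mm_\lam z\ge\lam z$ and $\mm_\lam^{-1}\ge0$ we get $\norm{\mm_\lam^{-1}}_z\le1/\lam$. We also have $\norm{\mm_\lam^{-1}}_z\le n\kappa^2$. For either choice of $\lam'$, therefore, $(\lam-\lam')\norm{\mm_\lam^{-1}}_z\le\frac12$. So for some $m=O(\log n\kappa)$, the matrix
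\[\mn:=\id-\mz^{(m)}\mm_{\lam'}=(\lam-\lam')\mm_\lam^{-1}+(\mm_\lam^{-1}-\mz^{(m)})\mm_{\lam'}\]
has $\norm\mn_z\le\frac34$. For some $m'=O(\log n\kappa)$, the matrix $\mt:=\sum_{i<m'}\mn^i\mz^{(m)}$ then satisfies
\[\norm{\mm_{\lam'}^{-1}-\mt}_2=\norm{\mn^{m'}\mm_{\lam'}^{-1}}_2\le\tfrac1{6\sqrt n}.\]
The vectors $x:=\mt\one$ and $y:=\mt^\top\one$ cost $O(\log^2n\kappa)$ products and satisfy the hypothesis of Lemma~\ref{lem:scaled} for $\lam'$. That lemma completes the phase. Its constants do not depend on earlier phases, so a union bound over the phases finishes the proof.
\end{proof}

\subsection{Markov chains and Perron roots}

For an ergodic chain with stationary distribution $\pi$, let $\tmix\ge1$ be a time at which the total variation distance to $\pi$ is at most $\frac14$ from every start. Then $\norm{(\mP^\top)^tp-\pi}_1\le2\cdot2^{-\lfloor t/\tmix\rfloor}$ for every distribution $p$ \cite[Section 4.5]{LP17}. Summing over $t$ gives
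\begin{equation}\label{eq:mix}
\norm{(1-\gamma)(\id-\gamma\mP^\top)^{-1}p-\pi}_1\le4\tmix/H.
\end{equation}

\begin{corollary}\label{cor:markov}
Policy evaluation and PageRank can be solved with probability $\ge1-\delta$ using $O(\log^{11}\frac{nH}\delta+\log\frac1\eps)$ products with $\mP$ and $\mP^\top$. The stationary distribution can be computed to $\ell_1$ error $\eps$ using $O(\log^{11}\frac{n\tmix}{\eps\delta})$ products.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:m} to $\mm=\frac1{2\sqrt n}(\id-\gamma\mP)$ with $\kappa=2nH$. For the second claim, solve PageRank to error $\eps/2$ with $H=8\tmix/\eps$, and use \eqref{eq:mix}.
\end{proof}

\begin{corollary}\label{cor:perron}
Let $\ma\ne0$ be entrywise nonnegative, with a positive eigenvector whose entries lie within a factor $\kappa$ of each other. Its spectral radius $\rho$ can be approximated within a factor $1+\eps$, with probability $\ge1-\delta$, using $O(\log^{12}\frac{n\kappa}{\eps\delta})$ products with $\ma$ and $\ma^\top$.
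\end{corollary}

\begin{proof}
The positive eigenvector has eigenvalue $\rho$. One product gives $\norm{\ma\one}_\infty\in[\rho,\kappa\rho]$. If $s\ge(1+\frac\eps3)\rho$, then $s\id-\ma$ is an invertible M-matrix with $\norm{s\id-\ma}_2\le2\sqrt n\kappa s$ and $\norm{(s\id-\ma)^{-1}}_\infty\le\frac\kappa{s-\rho}$.

To test a value $s$, run Theorem~\ref{thm:m} on $(s\id-\ma)/(2\sqrt n\kappa s)$ with condition bound $O(n\kappa^2/\eps)$, right-hand side $\one$, and accuracy $\frac1{2\sqrt n}$. Reject if the algorithm fails or exceeds its budget. Otherwise, accept exactly when its output satisfies $x>0$ and $\ma x<sx$ entrywise. Acceptance always certifies $s>\rho$, and every $s\ge(1+\frac\eps3)\rho$ is accepted with high probability. Bisection with $O(\log\frac\kappa\eps)$ tests proves the claim.
\end{proof}

\section{Solving without the transpose}\label{sec:one}

The approach of Section~\ref{sec:euler} needs products on both sides, as the following proposition shows. It is proved in Appendix~\ref{app:deferred}.

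\begin{proposition}\label{prop:lower}
Let $n$ be even and large. Consider any algorithm that makes at most $n/2$ products with $\ml$ and none with $\ml^\top$, and outputs an Eulerian Laplacian $\widehat\ml$. There is an Eulerian Laplacian with $\frac12\mpi\preceq\sym\ml\preceq2\mpi$ on which $\norm{\ml-\widehat\ml}_{\sym\ml}\ge\frac1{8\sqrt{\ln n}}$ with probability at least $\frac12$.
\end{proposition}

We therefore build a solver that keeps making products after it has been trained. Throughout this section $p\in\{1,\infty\}$, $K,H\ge1$, and $\ml$ is any real matrix such that
\begin{equation}\label{eq:resolvent}
\norm\ml_p\le2,\qquad\mr(s):=(\id+s\ml)^{-1}\text{ exists and }\norm{\mr(s)}_p\le K\text{ for all }0\le s\le H.
\end{equation}
A \emph{program} is a linear map given as a fixed sequence of vector additions, multiplications by explicit matrices, and products with $\ml$.

\begin{theorem}\label{thm:one}
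Assume \eqref{eq:resolvent}, and let $h:=\log_2(4H)$ and $\xi:=\log_2(2+\frac{\log_2(n/\eps)}h)$. For some
\[Q=2^{O(\sqrt{h\xi})}\cdot\poly\Big(K,\log\frac n{\eps\delta}\Big),\]
there is an algorithm that uses $Q$ products with $\ml$, none with $\ml^\top$, and $n^2Q$ further operations. With probability $\ge1-\delta$, it returns a program $\ms$ with $\norm{\ms-\mr(H)}_p\le\eps$. Applying $\ms$ takes at most $Q$ products and $nQ$ operations.
\end{theorem}

\subsection{Recovery on a Gaussian distribution}

A matrix $\mx\in\R^{n\times n}$ describes the random vector $\mx g$, where $g$ is a standard Gaussian. Let $\sigma(\mx)\in\R^n$ list the $\ell_2$ norms of the rows of $\mx$, which are the standard deviations of the coordinates of $\mx g$. Let $\size(\mx):=\norm{\sigma(\mx)}_p$. This is a norm on matrices, and the triangle inequality gives
\begin{equation}\label{eq:size}
\sigma(\mb\mx)\le|\mb|\,\sigma(\mx)\text{ entrywise},\qquad\size(\mb\mx)\le\norm\mb_p\size(\mx).
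\end{equation}
The second inequality uses that $\mb$ and $|\mb|$ have the same $\ell_p$ operator norm for $p\in\{1,\infty\}$. We need two known results.

\begin{fact}[Theorem 1, \cite{RWY10}]\label{fact:re}
Let $\mxi\in\R^{k\times n}$ have independent centered Gaussian rows with covariance $\boldsymbol\Sigma$, where all $\boldsymbol\Sigma_{jj}\le1$. With probability $1-O(e^{-\Omega(k)})$, every $v\in\R^n$ satisfies
\[\tfrac1{\sqrt k}\norm{\mxi v}_2\ge\tfrac14\norm{\boldsymbol\Sigma^{1/2}v}_2-9\sqrt{\tfrac{\ln n}k}\,\norm v_1.\]
\end{fact}

\begin{fact}[Frank--Wolfe; special case of Theorem 1, \cite{Jag13}]\label{fact:fw}
Let $a_1,\dots,a_n\in\R^k$ be unit vectors, and let $y$ lie in the convex hull of $\{\pm ra_j\}$. In $O(nk\theta^{-2})$ operations we can find $z$ with $O(\theta^{-2})$ nonzero entries, $\norm z_1\le r$, and $\norm{y-\sum_jz_ja_j}_2\le\theta r$.
\end{fact}

\begin{lemma}\label{lem:fit}
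Fix unknown $\mx,\mt\in\R^{n\times n}$, and let $\theta\in(0,\frac12]$. Suppose we are given $k=\Theta(\theta^{-2}\log\frac n\delta)$ independent pairs $(\mx g_s,\mt\mx g_s)$. In $n^2\poly(k)$ operations we can compute $\mz$, with $O(\theta^{-2})$ nonzero entries per row, such that with probability $\ge1-\delta$,
\[\size((\mz-\mt)\mx)\le\theta\norm\mt_p\size(\mx).\]
\end{lemma}

\begin{proof}
We prove the bound with $52\theta$ in place of $\theta$, which suffices after rescaling. Write $\sigma=\sigma(\mx)$. Discard the coordinates with $\sigma_j=0$, which almost surely are those that vanish in every sample. Let $\mxi$ have rows $(\mx g_s)^\top/\sqrt k$, let $\hat\sigma_j$ be the norm of its $j$th column, and let $\norm v_{\hat\sigma}:=\sum_j\hat\sigma_j|v_j|$. Apply Facts~\ref{fact:gauss} and~\ref{fact:re} to the standardized coordinates. With probability $\ge1-\delta$, we have $\frac12\sigma\le\hat\sigma\le2\sigma$ and
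\begin{equation}\label{eq:re}
\norm{\mx^\top v}_2\le4\norm{\mxi v}_2+2\theta\norm v_{\hat\sigma}\quad\text{for all }v.
\end{equation}

Let $t$ be the $i$th row of $\mt$, and let $w:=\norm t_{\hat\sigma}$. We know $y:=\mxi t$, and $w\ge\norm y_2$. Consider the computable objective
\[\Psi(z):=\norm{y-\mxi z}_2+\theta\norm z_{\hat\sigma}.\]
Our candidates are $z=0$ and the outputs of Fact~\ref{fact:fw} on the normalized columns of $\mxi$, scaled back, for the radii $r=2^j\norm y_2$ with $0\le j\le\lceil\log_2\frac1\theta\rceil$. If $w\ge\norm y_2/\theta$, or if $y=0$, then $\Psi(0)\le\theta w$. Otherwise some radius $r$ lies in $[w,2w]$, and its candidate has $\Psi(z)\le2\theta r\le4\theta w$.

Take the candidate $z$ with the smallest $\Psi$ as the $i$th row of $\mz$. Then $\norm{\mxi(z-t)}_2\le4\theta w$ and $\norm{z-t}_{\hat\sigma}\le5w$. By \eqref{eq:re},
\[\norm{\mx^\top(z-t)}_2\le26\theta w\le52\theta\,[\,|\mt|\sigma\,]_i.\]
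Taking the $\ell_p$ norm over $i$ proves the claim.
\end{proof}

\subsection{Recursive error reduction}

Fix a scale ratio $\nu\ge2$, and put
\[\Lambda:=8\nu K^2,\qquad\theta:=\Lambda^{-2},\qquad\eps_a:=K\Lambda^{-a}.\]
Write $\mr=\mr(s)$ and $\mr'=\mr(s/\nu)$. From $\id+s\ml=\nu(\id+\frac s\nu\ml)-(\nu-1)\id$ we obtain
\begin{equation}\label{eq:residentity}
\big(\id-(1-\tfrac1\nu)\mr'\big)\mr=\tfrac1\nu\mr',\qquad\big(\id-(1-\tfrac1\nu)\mr'\big)^{-1}=\id+(\nu-1)\mr.
\end{equation}
For any matrix $\mz$, let $\overline\mz:=\frac1\nu\id+(1-\frac1\nu)\mz$ and $\mf:=\mr'\overline\mz-\mz$. Then \eqref{eq:residentity} gives
\begin{equation}\label{eq:correct}
\mf=\big(\id-(1-\tfrac1\nu)\mr'\big)(\mr-\mz),\qquad\mr=\mz+\big(\id+(\nu-1)\mr\big)\mf.
\end{equation}
So correcting a guess $\mz$ takes one solve at the smaller scale, to find a small residual, and one less accurate solve at the same scale, applied to that residual.

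\paragraph{Algorithm $\Build(s,a,\mx)$.} The inputs are a scale $s\le H$, an integer $a\ge0$, and a program $\mx$.
\begin{enumerate}
\item If $a=0$, return $0$. Otherwise, if $s\le\frac14$, return $\sum_{i<m}(-s\ml)^i$ with $m=\lceil1+a\log_2\Lambda\rceil$.
\item Learn an explicit sparse $\mz$ with $\size((\mz-\mr(s))\mx)\le\theta\size(\mx)$.
\item Let $\ms_1:=\Build(s/\nu,\,a+1,\,\overline\mz\mx)$ and $\widetilde\mf:=\ms_1\overline\mz-\mz$.
\item Let $\ms_2:=\Build(s,\,a-1,\,\widetilde\mf\mx)$.
\item Return $\ms:=\mz+(\id+(\nu-1)\ms_2)\widetilde\mf$.
\end{enumerate}
We implement Step 2 in Section~\ref{ssec:onehomotopy}.

\begin{lemma}\label{lem:build}
If every execution of Step 2 succeeds, the output satisfies $\size((\ms-\mr(s))\mx)\le\eps_a\size(\mx)$. With $J:=\lceil\log_\nu(4H)\rceil$ and $D:=2J+a$, the recursion has at most
\[N:=(D+1)(eD/J)^J\]
calls, and applying $\ms$ takes $O(ND\log\Lambda)$ products.
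\end{lemma}

\begin{proof}
Let $j\le J$ be the least nonnegative integer with $s\nu^{-j}\le\frac14$. Step 3 changes $(j,a)$ to $(j-1,a+1)$, and Step 4 changes it to $(j,a-1)$. Both reduce $2j+a$ by one. Each call is therefore reached by at most $D$ steps, of which at most $J$ are of the first kind. This gives at most $(D+1)\sum_{i\le J}\binom Di\le N$ calls. Applying $\ms$ applies $\ms_1$ and $\ms_2$ once each, and each leaf uses $O(D\log\Lambda)$ products.

We prove the error bound by induction on $2j+a$. The cases in Step 1 follow from \eqref{eq:resolvent} and \eqref{eq:size}, using $\norm{s\ml}_p\le\frac12$ in the second. Otherwise $a\ge1$, and by homogeneity we may assume $\size(\mx)=1$. Step 2 gives $\size(\overline\mz\mx)\le K+\theta\le2K$. By \eqref{eq:correct}, $\size(\mf\mx)\le2K\theta$. The inductive bound for $\ms_1$ then yields
\[\size((\widetilde\mf-\mf)\mx)\le2K\eps_{a+1},\qquad\size(\widetilde\mf\mx)\le2K(\theta+\eps_{a+1}).\]
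By \eqref{eq:correct} again,
\[\ms-\mr=\big(\id+(\nu-1)\mr\big)(\widetilde\mf-\mf)+(\nu-1)(\ms_2-\mr)\widetilde\mf.\]
Using the inductive bound for $\ms_2$, and $\theta+\eps_{a+1}\le2K\Lambda^{-2}$, we conclude
\[\size((\ms-\mr)\mx)\le2\nu K^2\eps_{a+1}+4\nu K^2\Lambda^{-2}\eps_{a-1}=\frac{6\nu K^2}\Lambda\,\eps_a\le\eps_a.\qedhere\]
\end{proof}

\subsection{Homotopy method}\label{ssec:onehomotopy}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Set $\nu:=2^{\sqrt{h\xi}}$ and $\beta:=\nu^{1/\lceil4K\ln\nu\rceil}$, so that $1-\frac1\beta\le\frac1{4K}$. Consider the grid $H,H/\beta,H/\beta^2,\dots$, ending at its first element that is at most $\frac14$. It has $O(Kh)$ elements. If $s>\frac14$ is in the grid, then so is $s/\beta$, and $s/\nu$ is either in the grid or at most $\frac14$.

Let $\bar\eps:=\min\{\eps,\theta/16\}$ and $a_0:=\lceil\log_\Lambda(nK/\bar\eps)\rceil$. For the grid elements $s$ in increasing order, we compute and store $\ms_s:=\Build(s,a_0,\id)$. We return $\ms_H$.

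\emph{Accuracy on all inputs.} For $p=\infty$, we have $\size(\id)=1$ and $\norm\me_\infty\le\sqrt n\size(\me)$ for every matrix $\me$. For $p=1$, we have $\size(\id)=n$ and $\norm\me_1\le\size(\me)$. In both cases Lemma~\ref{lem:build} gives
\begin{equation}\label{eq:worst}
\norm{\ms_s-\mr(s)}_p\le n\eps_{a_0}\le\bar\eps.
\end{equation}

\emph{Implementing Step 2.} Whenever Step 2 is reached at a scale $s$, the program $\ms':=\ms_{s/\beta}$ has already been stored. By \eqref{eq:residentity} with $\beta$ in place of $\nu$,
\[\mr(s)=\tfrac1\beta\sum_{i\ge0}(1-\tfrac1\beta)^i\,\mr(s/\beta)^{i+1}.\]
Let $\mt$ consist of the first $m$ terms of this series, with $\ms'$ in place of $\mr(s/\beta)$. By \eqref{eq:worst}, $\norm{\ms'}_p\le2K$, so
\[\norm{\mt-\mr(s)}_p\le\bar\eps\sum_{i\ge0}(i+1)2^{-i}+2K4^{-m}\le\frac\theta2\]
for some $m=O(\log\Lambda)$. In particular $\norm\mt_p\le2K$. Apply Lemma~\ref{lem:fit} to $\mx$ and $\mt$ with accuracy $\frac\theta{4K}$. Both matrices are determined by earlier randomness, and we draw fresh Gaussians. By \eqref{eq:size}, the output meets the requirement of Step 2. We divide the failure probability $\delta$ evenly among the $O(KhN)$ executions.

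\emph{Cost.} The sample $\mx g$ is the vector that reaches the current call when the top-level program is run on $g$. Computing it uses only the parts already built, and costs no more than one application of a complete program. Its label $\mt\mx g$ costs $m$ further applications. Each execution of Step 2 needs $\poly(\Lambda,\log\frac{nhN}\delta)$ samples. The total number of products is therefore $\poly(N,\Lambda,h,\log\frac n\delta)$. The number of other operations is $n^2$ times a bound of the same form. Since the learned matrices are sparse, applying $\ms_H$ takes $n$ times such a bound.

It remains to bound $N$. We have $J=\lceil\sqrt{h/\xi}\,\rceil\ge h/\log_2\nu$ and $a_0=O(1+\frac{\log(n/\eps)}{\log\nu})$. Hence $D/J=O(2^\xi)$, and $\log N=O(J\xi)=O(\sqrt{h\xi}+\xi)$. Since $2^\xi=O(\log\frac n\eps)$ and $\Lambda=8K^22^{\sqrt{h\xi}}$, the stated bound on $Q$ follows.
\end{proof}

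\begin{corollary}\label{cor:bellman}
Policy evaluation can be solved with probability $\ge1-\delta$ using $2^{O(\sqrt{\log(nH/\eps)})}\polylog\frac1\delta$ calls to the Bellman operator. For every constant $c>0$, the number of calls is also at most $H^c\polylog\frac n{\eps\delta}$. The same bounds hold for PageRank using only $\mP^\top$, and for the stationary distribution with $H=8\tmix/\eps$.
\end{corollary}

\begin{proof}
A call at $0$ reveals $r$, and every further call gives a product with $\ml:=\gamma(\id-\mP)$. Each $\mr(s)$ is a convex combination of powers of $\mP$, so \eqref{eq:resolvent} holds with $p=\infty$ and $K=1$. Moreover $H\mr(H)=(\id-\gamma\mP)^{-1}$. Apply Theorem~\ref{thm:one} with accuracy $\eps/H$. The first bound follows from $h\xi=O(\log\frac{nH}\eps)$. The second follows from $2^\xi=O(\log\frac n\eps)$ and $\sqrt{h\xi}\le c'h+\xi/c'$ for any $c'>0$.

For PageRank, take $\ml:=\gamma(\id-\mP^\top)$ and $p=1$. For the stationary distribution, use \eqref{eq:mix}.
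\end{proof}

\begin{corollary}\label{cor:dense}
Let $\ma$ be an explicit matrix with $\norm\ma_\infty\le1$ and $\norm{\ma^{-1}}_\infty\le\kappa$, where $\kappa/(\eps\delta)\le\poly(n)$. Suppose $\norm{(\id+s\ma)^{-1}}_\infty\le K=n^{o(1)}$ for all $s\ge0$. Then with probability $\ge1-\delta$, we can compute $\ma^{-1}b$ to $\ell_\infty$ error $\eps\norm b_\infty$ in $n^{2+o(1)}$ operations. The resolvent condition holds with $K=2$ whenever $\ma^{-1}$ is row diagonally dominant with nonnegative diagonal.
\end{corollary}

\begin{proof}
Take $\ml=\ma$. Then $\ma^{-1}-H\mr(H)=\mr(H)\ma^{-1}=\frac1H(\id-\mr(H))\ma^{-2}$, which has norm at most $2K\kappa^2/H$. Apply Theorem~\ref{thm:one} with $H=4K\kappa^2/\eps$ and accuracy $\frac\eps{2H}$.

For the last claim, diagonal dominance gives $\norm{(\id+t\ma^{-1})^{-1}}_\infty\le1$ for all $t\ge0$. For $s>0$, we have $(\id+s\ma)^{-1}=\id-(\id+\frac1s\ma^{-1})^{-1}$.
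\end{proof}

\appendix
\section{Deferred proofs from Sections~\ref{sec:prelims} and~\ref{sec:one}}\label{app:deferred}

\begin{proof}[Proof of Fact~\ref{fact:mmw}]
The Golden--Thompson inequality and $e^z\le1+z+z^2$ for $|z|\le1$ give
\[\Tr e^{\ms_{t+1}}\le\Tr\big(e^{\ms_t}(\id+\eta\mg_t+\eta^2\mg_t^2)\big)\le\Tr e^{\ms_t}\cdot\exp\big(\eta\ip{\my_t}{\mg_t}+4\eta^2\big).\]
Multiply over $t$, and use $\Tr e^{\ms_0}=2n$ and $\Tr e^{\ms_T}\ge e^{\lam_{\max}(\ms_T)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Fix $u\in\{\pm1\}^n$ orthogonal to $\one$, let $g$ be a standard Gaussian in $\one^\perp$, and set
\[\ml:=\mpi-\frac{ug^\top}{2n\sqrt{\ln n}}.\]
With probability $1-o(1)$, we have $\norm g_\infty\le2\sqrt{\ln n}$ and $\norm g_2\le2\sqrt n$. In that case $\ml$ is an Eulerian Laplacian with $\frac12\mpi\preceq\sym\ml\preceq2\mpi$.

A product $\ml x$ reveals only $\ip gx$. Conditioned on the algorithm's randomness and its $n/2$ answers, $g$ is still a standard Gaussian on a subspace of dimension at least $\frac n2-1$. Hence the estimate $\hat g:=2\sqrt{\ln n}\,(\mpi-\widehat\ml)^\top u$ satisfies $\norm{g-\hat g}_2\ge\frac12\sqrt n$ with probability $1-o(1)$. On the other hand $g=2\sqrt{\ln n}\,(\mpi-\ml)^\top u$, so
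\[\norm{g-\hat g}_2\le2\sqrt{n\ln n}\,\norm{\ml-\widehat\ml}_2\le4\sqrt{n\ln n}\,\norm{\ml-\widehat\ml}_{\sym\ml}.\]
Averaging over $g$ gives a fixed instance with the stated property.
\end{proof}

\end{document}
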